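\documentclass[11pt]{article}

\usepackage{amssymb, amsmath, amsthm}
\usepackage[left=1in,top=1in,right=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}

\title{Induced subdivisions with prescribed residues\\ in graphs of large chromatic number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Thomassen proved that a graph of large chromatic number contains a subdivision of any given graph in which the length of each path has a prescribed residue modulo $q$. We prove that the subdivision can be chosen to be induced, unless the graph contains a large clique or a large induced Burling graph. As a corollary, we characterize when forbidding such induced subdivisions defines a $\chi$-bounded class. This extends the theorem of Scott and Seymour on holes of specific residue from cycles to all graphs.
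\end{abstract}

\section{Introduction}

We write $\chi(G)$ and $\omega(G)$ for the chromatic number and the clique number of a finite simple graph $G$. A class of graphs is \emph{hereditary} if it is closed under taking induced subgraphs, and it is \emph{$\chi$-bounded} if $\chi$ is at most a function of $\omega$ on the class. Given a graph $H$ and a map $\lambda:E(H)\to\mathbb{Z}_q$, a \emph{$\lambda$-subdivision} of $H$ is obtained by replacing each edge $e$ with a path whose length is at least 2 and is congruent to $\lambda(e)$ modulo $q$.

In 1983, Thomassen \cite{thomassen} showed that large chromatic number forces a $\lambda$-subdivision of $H$ as a subgraph. There are two known obstructions to an induced version of his theorem. The first is the complete graph. The second is Burling's sequence $B_1\subset B_2\subset\cdots$ of triangle-free graphs with $\chi(B_k)=k$ \cite{burling}. Pawlik et al.\ \cite{pawlik} represented these graphs by segments in the plane, so they contain no induced $\lambda$-subdivision of $K_5$. We prove that there is no third obstruction.

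\begin{theorem}\label{main}
For all $H$, $q$, $\lambda$ and $k$, every graph of sufficiently large chromatic number has an induced subgraph that is $K_k$, or $B_k$, or a $\lambda$-subdivision of $H$.
\end{theorem}

\noindent When $H$ is a cycle, this was proved by Scott and Seymour \cite{residue}, without the alternative $B_k$. For general $H$, the literature concerns subdivisions with no condition on the lengths, that is, $q=1$. Chudnovsky, Scott, and Seymour conjectured this case \cite[2.1]{chand}, and remarked that their methods do not work under parity constraints. Abrishami et al.\ \cite{abr} verified the conjecture for 2-controlled classes, and Hickingbotham, Illingworth, Micek, and Walczak \cite{himw} proved its analogue for induced minors.

Our subject is the case $q\geq2$, where the classes involved are much larger. For example, if $q=2$, $\lambda\equiv1$, and $H$ is not bipartite, then the graphs with no induced $\lambda$-subdivision of $H$ include all bipartite graphs. Hence they include a subdivision of every graph, and no theorem that assumes an excluded induced subdivision or induced minor applies to them. Theorem \ref{main} gives the following characterization at once.

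\begin{corollary}
The class of graphs with no induced $\lambda$-subdivision of $H$ is $\chi$-bounded if and only if some $B_k$ contains an induced $\lambda$-subdivision of $H$.
\end{corollary}

\noindent A \emph{lantern} consists of a tree on at least two vertices and one more vertex that is adjacent to all the leaves, and possibly to other vertices. If it is adjacent only to the leaves, the lantern is a \emph{chandelier}. Every $\lambda$-subdivision of a lantern is a chandelier, and every chandelier is an induced subgraph of some $B_k$ \cite{chand}. This yields the next statement, in which the triangle corresponds to the theorem of \cite{residue}.

\begin{corollary}
For every lantern $H$ and all $q$ and $\lambda$, the class of graphs with no induced $\lambda$-subdivision of $H$ is $\chi$-bounded.
\end{corollary}

\noindent A \emph{$t$-minor} is obtained by deleting vertices and by contracting all edges at a vertex whose neighborhood is stable (see \cite{tperfect}). A subdivision of $H$ in which all paths are odd has $H$ as a $t$-minor, so we also obtain the following.

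\begin{corollary}
A class of graphs closed under $t$-minors is $\chi$-bounded if and only if it omits some $B_k$.
\end{corollary}

We build on the method that Suk \cite{suk}, following McGuinness \cite{mcg}, used to color $x$-monotone curves. There, nested distance layers supply connections from outside, and an ordered graph is cut into intervals of large chromatic number to control what these connections meet. Both steps rely on the plane. Lemmas \ref{key} and \ref{separate} replace them in arbitrary graphs.

Several other ideas are borrowed. Lemma \ref{key} is close in spirit to the main theorem of \cite{himw}, which we do not use, and its proof extends precolorings as in \cite{bonamy}. We iterate it in the manner of Klein, Plotkin, and Rao \cite{kpr}. The division into cases by the chromatic number of balls goes back to Scott \cite{scott}, and lengths are adjusted by chaining pairs of paths as in \cite{residue,tperfect}.

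\section{Definitions and notation}

We identify a set of vertices with the subgraph that it induces. Two sets are \emph{anticomplete} if they are disjoint and no edge joins them. Distances $d(\cdot,\cdot)$ and balls are taken in the ambient graph $G$ unless we say otherwise. Let $\chi^\rho(G)$ be the largest chromatic number of a ball of radius $\rho$. A hereditary class is \emph{$\rho$-controlled} if $\chi$ is at most a function of $\chi^\rho$ on the class. Most of our work goes into the following theorem.

\begin{theorem}\label{local}
For all $H$, $q$, $\lambda$ and $\tau$, every graph $G$ with $\chi^2(G)\leq\tau$ and sufficiently large chromatic number contains an induced $\lambda$-subdivision of $H$.
\end{theorem}

\noindent In particular, Thomassen's theorem holds for induced subgraphs in graphs with no cycle of length 3 or 5.

An \emph{independent multicover} of a set $C$, of \emph{length} $m$, consists of vertices $z_1,\dots,z_m$ and sets $A_1,\dots,A_m$ with the following properties. The sets $\{z_l\}$, $A_l$ and $C$ are pairwise disjoint. Each $z_l$ is adjacent to all of $A_l$, and is anticomplete to $C$ and to $\{z_j\}\cup A_j$ for $j\neq l$. Every vertex of $C$ has a neighbor in each $A_l$. Apart from Ramsey's theorem, the proof of Theorem \ref{main} quotes only the main technical lemma of Abrishami et al.

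\begin{lemma}[{\cite[Section 2.3]{abr}}]\label{quoted}
Let $\mathcal{G}$ be a 2-controlled hereditary class, and fix $\kappa,k,\tau,m,s$. Suppose that every $G\in\mathcal{G}$ has $\omega(G)\leq\kappa$, has no induced $B_k$, satisfies $\chi(N(v))\leq\tau$ for all $v$, and satisfies $\chi(C)\leq s$ whenever $C$ has an independent multicover of length $m$. Then $\chi$ is bounded on $\mathcal{G}$.
\end{lemma}

Since the interiors of unwanted paths can be deleted, we may assume that $H=K_h$ with $h\geq3$. We fix $h$, $q$ and $\lambda$ from now on, and call an induced $\lambda$-subdivision of $K_h$ a \emph{good subdivision}.

We say that $G$ is \emph{$(\kappa,\tau)$-tame} if $\omega(G)\leq\kappa$ and every set with chromatic number greater than $\tau$ contains a clique of size $\kappa$. In such a graph, $\chi(N(v))\leq\tau$ for all $v$. The words ``sufficiently large'' always refer to a bound that depends on the parameters already fixed, and not on $G$.

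Let $F$ be the graph obtained from $K_h$ by replacing each edge with a path of length $q$. A \emph{switch} between two vertices is a pair of induced paths joining them whose lengths differ by one. Its \emph{interior} is the union of the interiors of the two paths. A \emph{frame} consists of a stable set $\{z_l:l\in V(F)\}$ and a switch between $z_i$ and $z_j$ for each $ij\in E(F)$, such that the interior of each switch is anticomplete to the other interiors and to the other vertices $z_l$. A chain of $q$ switches offers $q+1$ consecutive lengths, so every frame contains a good subdivision.

\medskip

\noindent\textbf{Organization.} Section 3 contains two lemmas on graphs with ordered vertices. In Section 4 we find good subdivisions in tame graphs, in three different situations. Section 5 combines them by induction on the clique number.

\section{Combinatorial coloring lemmas}

The first lemma cuts a graph into intervals of large chromatic number with respect to many orders at once.

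\begin{lemma}\label{separate}
Fix $N,M,s,\tau$ and let $m=N!\,M$. Let $\varphi_1,\dots,\varphi_m$ map a set $C\subseteq V(G)$ to linearly ordered sets, so that every fiber has chromatic number at most $\tau$. Let $U_1,\dots,U_N\subseteq C$, not necessarily distinct, have sufficiently large chromatic number. Then we can shrink and renumber these sets, and choose a set $I$ of $M$ indices, so that $\chi(U_a)>s$ for all $a$, and
$$\varphi_l(w)<\varphi_l(v)\qquad\text{whenever } l\in I,\ v\in U_a,\ w\in U_b,\ a<b.$$
\end{lemma}

\begin{proof}
Fix $l$ and $a\neq b$, and suppose that $\chi(U_a),\chi(U_b)>2x+\tau$. Take the least $\theta$ such that, in one of the two sets, the part with $\varphi_l\leq\theta$ has chromatic number greater than $x$. Keep this part of that set. In the other set, the part with $\varphi_l\leq\theta$ has chromatic number at most $x+\tau$, and we keep the rest. Both sets still have chromatic number greater than $x$, and $\varphi_l$ separates them.

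After doing this for all $l,a,b$, each $\varphi_l$ orders the $N$ sets linearly. Some $M$ of these orders coincide.
\end{proof}

Let $X$ and $Y$ be disjoint, let $Y$ be linearly ordered, and suppose that every $v\in X$ has a neighbor in $Y$. The first such neighbor is the \emph{parent} $p(v)$. An edge $uv$ of $X$ is \emph{square} if $p(u)$ is not adjacent to $v$ and $p(v)$ is not adjacent to $u$. This notion and the next lemma are essentially due to Chudnovsky, Scott, Seymour, and Spirkl \cite{longodd}. We include a proof.

\begin{lemma}\label{exit}
Let $G$ be $(\kappa,\tau)$-tame, with $X$ and $Y$ as above. Then every clique of size $\kappa$ in $X$ has a square edge. Moreover, if $\chi(X)>s+2\tau+\tau^2$, then there are a square edge $uv$ and a connected set $D\subseteq X$ with $\chi(D)>s$ such that
\begin{enumerate}
\item $v$ has a neighbor in $D$ and $u$ has none, and
\item $p(w)$ comes after $p(u)$ and $p(v)$ for all $w\in D$. In particular, $p(u)$ and $p(v)$ have no neighbor in $D$.
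\end{enumerate}
\end{lemma}

\begin{proof}
In a clique of size $\kappa$, take $v$ whose parent is last. Since $\omega(G)\leq\kappa$, some $u$ in the clique is not adjacent to $p(v)$. Then $p(u)$ comes strictly before $p(v)$, so $uv$ is square.

Let $B$ be the set of $v\in X$ that have a neighbor in a connected set $D_v\subseteq X$ with $\chi(D_v)>s+\tau$, all of whose parents come after $p(v)$. Suppose that a component of $X\setminus B$ has chromatic number greater than $s+2\tau$. Delete from it the vertices with the earliest parent. Some component of the rest has chromatic number greater than $s+\tau$, and a deleted vertex has a neighbor in it. That vertex belongs to $B$, a contradiction. Hence $\chi(B)>\tau^2$.

A set with no square edge has chromatic number at most $\tau$. So the graph of square edges on $B$ has a component $B'$ with $\chi(B')>\tau$. Take $v_0\in B'$ whose parent is last, and let $D'$ be a component of $D_{v_0}\setminus N(v_0)$ with $\chi(D')>s$. If some vertex of $B'$ has a neighbor in $D'$, put $D=D'$. Otherwise put $D=D'\cup\{x\}$, where $x\in D_{v_0}\cap N(v_0)$ has a neighbor in $D'$, and note that $B'\not\subseteq N(x)$. In both cases, some but not all vertices of $B'$ have a neighbor in $D$. A square edge joins vertices of the two kinds.
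\end{proof}

\section{Using the induction hypothesis}

The induction in Section 5 will allow us to assume that $G$ is tame. The first two subsections treat the case in which balls of large radius have small chromatic number, and the third treats the remaining cases.

\subsection{Key lemma}

Let $G$ be any graph, let $X\subseteq V(G)$ be connected, and let $c$ be a positive integer. A vertex $x$ of $G$ \emph{shades} $v\in X$ if
$$d(x,v)<d(x,X)+c.$$
Thus a vertex of $X$ shades only vertices at distance less than $c$ from it. By the triangle inequality, a vertex shaded by some vertex of a path of length $\ell$ with both ends in $X$ is at distance less than $\ell+c$ from each end.

Let $\Lambda$ be a connected set whose vertices are all within distance $13c$ of $X$. The \emph{shell} of $\Lambda$ consists of the vertices of $X$ that are within distance $13c$ of $\Lambda$ and are shaded by no vertex of $\Lambda$.

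\begin{lemma}\label{key}
If $\chi^{4c}(G)\leq s$ and every shell has chromatic number at most $s$, then $\chi(X)\leq11s$.
\end{lemma}

\begin{proof}
Call a nonempty set $A\subseteq X$ \emph{linked} if it becomes connected when all its pairs at distance at most $2c$ are made adjacent. Adding to $A$ a shortest path for each such pair gives a connected set $\widehat A$, which shades only vertices at distance less than $3c$ from $A$.

A pair $(A,W)$ is \emph{admissible} if $A$ is linked, $W\subseteq X$ is connected, and $d(A,W)\leq2c$. A vertex $v\in X$ is \emph{anchored} for this pair if there is a walk in $X$ from $v$ to a vertex within distance $4c$ of $A$, all of whose vertices except possibly the last are at distance at least $4c$ from $W$. The components of the set of unanchored vertices of $X$ are the \emph{regions} of the pair. For a region $R$, let $\partial R$ be the set of its vertices that have a neighbor in $X\setminus R$. This set is nonempty. The definitions give the following.

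\begin{enumerate}
\item[(i)] If $d(v,A)\leq4c$, then $v$ is anchored. If $d(v,A)>4c$ and $d(v,W)<4c$, then it is not.
\item[(ii)] If $v$ has an anchored neighbor and $d(v,W)\geq4c$, then $v$ is anchored. Hence $d(v,W)<4c$ for all $v\in\partial R$.
\item[(iii)] An anchored vertex stays anchored when $A$ grows and $W$ shrinks.
\end{enumerate}

\begin{observation}\label{step}
Every region $R$ of an admissible pair $(A,W)$ contains a set $S\supseteq\partial R$ with $\chi(S)\leq5s$, such that each component of $R\setminus S$ is a region of some admissible pair.
\end{observation}

\begin{proof}
We construct linked sets $A=A_0\subseteq A_1\subseteq\cdots\subseteq A_n$. Given $A_{k-1}$, call $z\in\partial R$ \emph{uncovered} if $d(z,A_{k-1})>4c$, and stop if there is no such vertex. Otherwise, let $W_k$ be a shortest path in $W$ from the vertices within distance $2c$ of $A_{k-1}$ to the vertices within distance $4c$ of an uncovered vertex. It exists by (ii). Put $A_k=A_{k-1}\cup W_k$. Each step covers a new vertex, so the process ends.

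Call $W_k$ \emph{long} if it has at least two vertices. By minimality, a long $W_k$ is at distance at least $2c$ from $A_{k-1}$, and at least $4c$ from every vertex uncovered at step $k$. In particular, the long paths are pairwise at distance at least $2c$.

Put $W_{n+1}=X$. A \emph{child} is a region of one of the admissible pairs $(A_{k-1},W_k)$, $1\leq k\leq n+1$, that is contained in $R\setminus\partial R$. Let $R'$ and $R''$ be children with indices $k<j$. By (ii), all neighbors of $R'$ in $X\setminus R'$ are within distance $4c$ of $W_k\subseteq A_{j-1}$, so by (i) none of them lies in $R''$. Hence $R''$ is contained in $R'$ or anticomplete to it. Let $S$ be the set of vertices of $R$ that lie in no child. The components of $R\setminus S$ are then the maximal children.

We claim that every $v\in S$ satisfies
\begin{equation}\label{where}
d(v,\partial R)\leq8c\qquad\text{or}\qquad d(v,W_k)=4c\ \text{ for some long }W_k.
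\end{equation}
Note that a connected subset of $X$ that contains $v$ and avoids $\partial R$ lies in $R\setminus\partial R$. All of $\partial R$ is anchored for $(A_n,X)$. As $v$ lies in no child, $v$ is anchored for this pair too, so $d(v,A_n)\leq4c$. Take the least $k$ with $d(v,A_k)\leq4c$. Then $k\geq1$ and $d(v,W_k)\leq4c$. If $W_k$ is a single vertex, then $d(v,\partial R)\leq8c$. If $W_k$ is long, then all of $\partial R$ is anchored for $(A_{k-1},W_k)$: use (i) for covered vertices, and (ii) and (iii) for uncovered ones. So $v$ is anchored for this pair, and (i) gives $d(v,W_k)=4c$. This proves (\ref{where}). It follows that $d(v,W)\leq12c$ for all $v\in S$.

Now we remove three shells from $S$. First remove the vertices within distance $13c$ of $A$. They lie in the shell of $\widehat A$, since $d(R,A)>4c$. Next remove the vertices at distance at least $3c$ from $W$, which lie in the shell of $\widehat{A\cup W}$.

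For each $z\in\partial R$, take an anchored neighbor $x_0$ and a walk $x_0,\dots,x_t$ showing that it is anchored for $(A,W)$. If $t\geq1$, add to $\widehat A$ the vertices $x_0,\dots,x_{t-1}$ and a shortest path from $x_{t-1}$ to $A$, which has length at most $4c+1$. Let $\Lambda$ be the resulting connected set. Every vertex of $\partial R$ is within distance $4c+1$ of $\Lambda\cap X$. A remaining vertex $v\in S$ has $d(v,A)>13c$ and $d(v,W)<3c$, whereas $d(x_i,W)\geq4c$ for $i<t$. So $\Lambda$ does not shade $v$. Remove the shell of $\Lambda$, and let $S'$ be what is left of $S$. Every vertex of $S'$ is at distance more than $13c$ from $\Lambda$, and therefore satisfies the second alternative in (\ref{where}).

Join each long $W_k$ to $\Lambda\cap X$ by a path of length at most $8c+1$. These joining paths shade no vertex of $S'$. Hence the vertices of $S'$ at distance at least $c$ from all long paths lie in one shell, namely that of the union of $\Lambda$, the long paths, and the joining paths.

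Finally, for each long $W_i$, let $T_i$ be the set of vertices of $S'$ at distance less than $c$ from $W_i$. Such a vertex is at distance more than $c$ from every other long path, and at distance $4c$ from one of them. So $T_i$ lies in the shell of the same union with $W_i$ and its joining path left out. The sets $T_i$ are pairwise anticomplete, so together they have chromatic number at most $s$. Altogether $\chi(S)\leq5s$.
\end{proof}

Take two disjoint palettes of $5s$ colors. By induction on $|R|$, every region $R$ can be colored from them so that $\partial R$ uses only a specified palette. Indeed, use that palette on the set $S$ of Observation \ref{step}, and color each component $R'$ of $R\setminus S$ so that $\partial R'$ uses the other one. For any $x\in X$, the regions of $(\{x\},X)$ cover all of $X$ outside a ball of radius $4c$. Therefore $\chi(X)\leq10s+s$.
\end{proof}

\subsection{Finding special configurations}

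Iterating Lemma \ref{key} gives many connected sets, each of which can be reached from every vertex of one set of large chromatic number without touching the others.

\begin{lemma}\label{lakes}
Fix $m,s,\tau$ and let $L=260\cdot14^{m-1}$. If $\chi^L(G)\leq\tau$ and $\chi(G)$ is sufficiently large, then there are a set $C$ with $\chi(C)>s$, connected sets $\Lambda_1,\dots,\Lambda_m$, and paths $P_l(v)$ of length at most $L$ from each $v\in C$ to each $\Lambda_l$, such that
\begin{enumerate}
\item the sets $\Lambda_l$ are pairwise anticomplete and at distance at least 20 from $C$,
\item $P_l(v)$ is anticomplete to $\Lambda_j$ for $j\neq l$, and
\item the vertex $t$ steps along $P_l(v)$ is at distance $t$ from $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $c_l=20\cdot14^{m-l}$, and let $X_0$ be a component of $G$ of largest chromatic number. Given $X_{l-1}$, Lemma \ref{key} with $c=c_l$ gives a connected set $\Lambda_l$ whose shell has large chromatic number. The distances from the vertices of this shell to $\Lambda_l$ lie between $c_l$ and $13c_l$. So the shell has a connected subset $X_l$ of large chromatic number on which this distance is constant. Put $C=X_m$, and let $P_l(v)$ be a shortest path from $v$ to $\Lambda_l$. The vertex $t$ steps along it is at distance $t$ from $X_l$, which gives property 3.

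Let $l<j$. Every vertex of $\Lambda_j\cup P_j(v)$ is within distance $13c_j\leq c_l-2$ of $X_l$, so this set is anticomplete to $\Lambda_l$. Finally, suppose that $x\in\Lambda_j$ is equal or adjacent to the vertex $t$ steps along $P_l(v)$. Since $X_{j-1}\subseteq X_l$, we have
$$d(x,v)\leq t+1\leq d(x,X_{j-1})+2.$$
Then $x$ shades $v$ at stage $j$, contrary to $v\in X_j$.
\end{proof}

We call the sets $\Lambda_l$ \emph{lakes} and the paths $P_l(v)$ \emph{legs}. A \emph{spider} consists of a vertex $z$ and connected sets $M_1,\dots,M_{h-1}$, its \emph{arms}, such that
\begin{enumerate}
\item each $M_i$ contains a neighbor of $z$ and a specified vertex $e_i\in C$,
\item for any choice of $l_1,\dots,l_{h-1}$, the sets $M_i\cup P_{l_i}(e_i)$ avoid $z$ and are pairwise anticomplete, and
\item $z$ and the arms are anticomplete to all lakes.
\end{enumerate}

\begin{lemma}\label{spider}
In the setting of Lemma \ref{lakes}, there is $R=R(h,\kappa,L)\geq4L$ with the following property. If $\omega(G)\leq\kappa$, $\chi^{R+3}(G)\leq\tau$, and $Y\subseteq C$ has sufficiently large chromatic number, then there is a spider inside the ball of radius $2R+8$ about some $y\in Y$.
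\end{lemma}

\begin{proof}
Let $n$ be large in terms of $h$ and $\kappa$, let $\Delta=2L+10$, and let $R=n(2\Delta+1)$. A \emph{wire} is a path that stays within distance $R$ of its first vertex and ends at distance exactly $R$ from it.

Put $Y_0=Y$. Given $Y_{i-1}$, take a maximal family of wires in $Y_{i-1}$ that are pairwise at distance at least 8. The vertices within distance 3 of the family have chromatic number at most $\tau$. So do the vertices of $Y_{i-1}$ at distance at least 8 from it, because they contain no wire. Let $Y_i$ be the rest of $Y_{i-1}$. If $\chi(Y)>2n\tau$, there is a vertex $y\in Y_n$. We obtain wires $W_1,\dots,W_n$, pairwise at distance at least 4, each at distance at most 7 from $y$.

Each wire has vertices at all distances $0,\dots,R$ from its first vertex. So we can greedily choose $e_i\in W_i$ such that $y,e_1,\dots,e_n$ are pairwise at distance more than $\Delta$. Follow $W_i$ from $e_i$ until the distance to $y$ first becomes 8, and continue along a shortest path to $y$. For $1\leq t\leq8$, let $M_i^t$ be the initial part of this path that ends at distance $t$ from $y$. The sets $M_i^8$ are pairwise anticomplete.

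Suppose that many of the sets $M_i^t$ are pairwise anticomplete, and let $g_i$ be the vertex following $M_i^t$. It can be adjacent only to the last vertex of each $M_j^t$. If some $g_i$ has neighbors in $h-1$ of these sets, take it as $z$ and take the sets as arms. Otherwise we can keep a fraction $1/(2h)$ of the indices so that $g_i$ has no neighbor in $M_j^t$ for $j\neq i$. By Ramsey's theorem, many of these $g_i$ are pairwise nonadjacent, and their sets $M_i^{t-1}$ are pairwise anticomplete. The process finds $z$ at the latest when $t=1$, where all $g_i$ equal $y$.

Since $z$ and the arms stay within distance 8 of $C$, they are anticomplete to the lakes. A leg from $e_i$ is anticomplete to the ball of radius 8 about $y$, and to the legs from the other $e_j$. The vertex $t$ steps along it is at distance at least $\max(t,4-t)\geq2$ from every other wire $W_j$. Hence we have a spider.
\end{proof}

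\begin{lemma}\label{far}
There is $\rho_0=\rho_0(h,q,\kappa)$ such that, for every $\tau$, each $(\kappa,\tau)$-tame graph $G$ with $\chi^{\rho_0}(G)\leq\tau$ and sufficiently large chromatic number contains a good subdivision.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lakes} with $m=q\binom h2$, and reserve $q$ lakes for each edge of $K_h$. Let $R'=2R+L+8$ and $\rho_0=3R'$. Apart from the lakes, we will use at most $h+m$ \emph{pieces}, each inside the ball of radius $R'$ about a \emph{base} in $C$. Call a vertex of $C$ \emph{free} if it is at distance more than $\rho_0$ from all bases chosen so far. The free vertices always have large chromatic number, and their legs are anticomplete to the earlier pieces. Each new base will be free, so the pieces will be pairwise anticomplete.

First choose $h$ spiders by Lemma \ref{spider}. Their centers are the branch vertices. For each pair of centers $z,z'$, use one arm of each spider. Join the arm of $z$ by a leg to the first lake reserved for $zz'$, and the arm of $z'$ to the last. Each spider together with its legs is a piece.

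Fix $z,z'$ and name their lakes $\Lambda_1,\dots,\Lambda_q$. For $t=1,\dots,q$ we construct a set $J_t$, a vertex $v_t\in J_t$, and a connected set $E_t\supseteq\Lambda_t$ disjoint from $J_t$, such that
\begin{enumerate}
\item $J_t$ contains induced paths from $z$ to $v_t$ whose lengths take $t$ consecutive values modulo $q$,
\item $v_t$ is the only vertex of $J_t$ with a neighbor in $E_t$.
\end{enumerate}
Start with $v_1=z$ and $J_1=\{z\}$, and let $E_1$ consist of the arm of $z$, its leg, and $\Lambda_1$.

Let $t<q$. For each vertex $y$ that is the second vertex of a leg $P_t(x)$ with $x$ free, fix one such $x$ and an induced path $R_y$ from $y$ to $v_t$ in $(P_t(x)\setminus\{x\})\cup E_t\cup\{v_t\}$. The set $R_y\setminus\{y\}$ is anticomplete to the free vertices. Classify the vertices $y$ by the length of $R_y$ modulo $q$. For some class $Y$, the set $X$ of free vertices with a neighbor in $Y$ has large chromatic number. Order $Y$ arbitrarily, and let $uv$ and $D$ be given by Lemma \ref{exit}, with $\chi(D)>\tau$.

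The set $D$ does not lie in the ball of radius $2L+3$ about $v$. So it contains a path $Q$ inside that ball, from a neighbor of $v$ to a vertex $w$ with $d(v,w)=2L+3$. Put
$$v_{t+1}=v,\qquad J_{t+1}=J_t\cup R_{p(u)}\cup R_{p(v)}\cup\{u,v\},\qquad E_{t+1}=Q\cup P_{t+1}(w)\cup\Lambda_{t+1}.$$
The new piece has base $v$, and consists of $u$, $v$, $Q$, and the parts of the three legs used.

Each induced path from $z$ to $v_t$ in $J_t$ extends to two induced paths ending at $v$: one along $R_{p(v)}$, and one along $R_{p(u)}$ and through $u$. Their lengths differ by 1 modulo $q$, which gives property 1. For property 2, $Q$ is anticomplete to $u$, $p(u)$ and $p(v)$ by Lemma \ref{exit}, and to the rest of $J_{t+1}\setminus\{v\}$ because its vertices are free. The vertices of $J_{t+1}$ in the new piece are within distance $L+1$ of $v$, so they are anticomplete to $P_{t+1}(w)$. All other pairs are covered by Lemma \ref{lakes} and the separation of the pieces.

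Finally, take an induced path from $v_q$ to $z'$ through $E_q$ and the leg and arm of $z'$. Together with a suitable path in $J_q$, it forms an induced path from $z$ to $z'$ of the required residue. Different edges of $K_h$ use different lakes, and use different pieces or different arms of a spider. So these paths form a good subdivision.
\end{proof}

\subsection{Finding frames}

\begin{lemma}\label{middle}
Let $\rho\geq3$, and let $\mathcal{G}$ be a $\rho$-controlled hereditary class of $(\kappa,\tau)$-tame graphs with $\chi^{\rho-1}\leq\tau$. If $\chi$ is unbounded on $\mathcal{G}$, then some graph in $\mathcal{G}$ contains a frame.
\end{lemma}

\begin{proof}
We may assume that one of the following holds.
\begin{enumerate}
\item[(A)] For every $s$, each graph in $\mathcal{G}$ of sufficiently large chromatic number has two anticomplete sets of chromatic number greater than $s$.
\item[(B)] No graph in $\mathcal{G}$ has two anticomplete sets of chromatic number greater than $\tau$.
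\end{enumerate}
Indeed, if (A) fails for some $s$, we pass to the hereditary subclass of graphs with no such pair of sets, and increase $\tau$.

Let $N=|E(F)|$ and $m=N!\,|V(F)|$. Take $G\in\mathcal{G}$ of sufficiently large chromatic number, and put $X_0=V(G)$. Given $X_{l-1}$, choose $z_l\in X_{l-1}$ whose ball of radius $\rho$ in the subgraph $X_{l-1}$ has large chromatic number. Discard from this ball the vertices within distance $\rho-1$ of $z_l$ in $G$. Since $\chi(N(z_l))\leq\tau$, there are a stable set $A_l\subseteq N(z_l)\cap X_{l-1}$ and a set $X_l\subseteq X_{l-1}$ of large chromatic number such that
$$d(v,z_l)=\rho\quad\text{and}\quad d(v,A_l)=\rho-1\qquad\text{for all }v\in X_l.$$
Put $C=X_m$. As $\rho\geq3$, the sets $\{z_l\}\cup A_l$ are pairwise anticomplete.

Order each $A_l$, and for $v\in C$ let $\varphi_l(v)$ be the first vertex of $A_l$ at distance $\rho-1$ from $v$. Apply Lemma \ref{separate}, starting from $N$ pairwise anticomplete subsets of $C$ in case (A), and from $N$ copies of $C$ in case (B). We obtain disjoint sets $U_1,\dots,U_N$ of large chromatic number, and an index set that we identify with $V(F)$. For these indices put $A_l^a=\varphi_l(U_a)$. Then
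\begin{equation}\label{gap}
d(A_l^b,U_a)\geq\rho\qquad\text{for }a<b.
\end{equation}
An \emph{$(l,a)$-route} is a path of length $\rho$ from $U_a$ to $z_l$ whose penultimate vertex, the \emph{knee}, is in $A_l^a$. The vertices before the knee are \emph{low}. A route is a shortest path, and the vertex $t$ steps along it is at distance $t$ from $C$.

We build the switches one at a time, using $U_a$ for the $a$-th edge $ij$ of $F$. At each step we delete sets of bounded chromatic number from the later sets $U_b$, and leave the sets $A_l^b$ unchanged.

Let $Y$ be the set of second vertices of $(i,a)$-routes. For each $y\in Y$ fix the part $R_y$ of one such route from $y$ to $z_i$. Let $\psi(y)$ be the first vertex of $A_j^a$ with a neighbor in $R_y$, or $\infty$ if there is none. Such a neighbor must be the last low vertex, since $d(A_j,C)=\rho-1$. Order $Y$ so that $\psi$ is nonincreasing. Lemma \ref{exit}, applied to $U_a$ and $Y$, gives $uv$ and a set $D$ of large chromatic number. Put
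$$T=\{u,v\}\cup R_{p(u)}\cup R_{p(v)}.$$
Then $T$ contains induced paths of lengths $\rho$ and $\rho+1$ from $z_i$ to $v$, and $D$ is anticomplete to $T\setminus\{v\}$.

Let $W$ be the set of vertices of $D$ at distance at least $\rho$ from $T$, and from $\psi(p(u))$ and $\psi(p(v))$ when these are vertices. Then $\chi(W)>\tau$. We claim that each $w\in W$ starts a $(j,a)$-route anticomplete to $T$. Only the knee needs attention. If $\psi(p(w))=\infty$, then $\psi(p(u))=\psi(p(v))=\infty$, and any route will do. Otherwise, follow the low vertices of $R_{p(w)}$ and use $\psi(p(w))$ as the knee. By the choice of $W$, this knee differs from $\psi(p(u))$ and $\psi(p(v))$. So it strictly precedes both, and has no neighbor in $T$. This proves the claim.

Delete from the later sets all vertices within distance $\rho-1$ of $T$. In case (B), delete also those with no neighbor in $W$, which have chromatic number at most $\tau$. Let $Z$ be the union of what remains of the later sets. Follow a path in $D$ from a neighbor of $v$ toward $W$, and stop at the first vertex $x$ that lies in $W$ or has a neighbor in $Z$. Call this path $Q$. If $x\in W$, put $w=x$. Otherwise we are in case (B), and we continue from $x$ to a neighbor $w'\in Z$, and from there to a neighbor $w\in W$.

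Append the route from $w$ given by the claim. This produces a connected set, anticomplete to $T\setminus\{v\}$, that contains $z_j$ and a neighbor of $v$. An induced path from $v$ to $z_j$ through it completes the two paths in $T$ to a switch. Let $S_a$ be its interior. At most $3\rho+4$ vertices of $S_a$ lie outside $Q\setminus\{x\}$, and we call them \emph{marked}. Delete from the later sets all vertices within distance $\rho-1$ of a marked vertex.

It remains to check that $S_a$ is anticomplete to $S_b$ for $a<b$. Every vertex of $S_b$ is of one of three kinds.
\begin{enumerate}
\item A vertex of $C$. It survived step $a$, so it is anticomplete to the marked vertices and, by the choice of $x$, to $Q\setminus\{x\}$.
\item A low vertex of a route, other than the first. It is within distance $\rho-2$ of a surviving vertex, so it is anticomplete to the marked vertices. It is also within distance $\rho-2$ of some $A_l^b$, so it is anticomplete to $Q\subseteq U_a$ by (\ref{gap}).
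\item A knee. By (\ref{gap}), it is anticomplete to $U_a$ and to the low vertices of $S_a$, and it differs from the knees of $S_a$. It has no neighbor in $C$, and the union of the sets $A_l$ is stable.
\end{enumerate}
Finally, the only possible neighbors of $z_l$ in $S_a$ are knees in $A_l$. Hence the switches form a frame.
\end{proof}

\begin{lemma}\label{near}
For all $\kappa$ and $\tau$ there are $m$ and $s$ with the following property. If $G$ is $(\kappa,\tau)$-tame and a set $C$ with $\chi(C)>s$ has an independent multicover of length $m$, then $G$ contains a frame.
\end{lemma}

\begin{proof}
Let $N$ be large in terms of $h$, $q$ and $\kappa$, and let $M=\kappa^{2N}N$. Order each $A_l$, and let $p_l(v)$ be the first neighbor of $v\in C$ in $A_l$. Lemma \ref{separate} gives a set $I$ of $M$ indices and disjoint sets $U_1,\dots,U_N\subseteq C$ of large chromatic number, such that $p_l(U_b)$ is disjoint from $p_l(U_a)$ and anticomplete to $U_a$ whenever $l\in I$ and $a<b$.

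We choose cliques $C_a\subseteq U_a$ of size $\kappa$ in turn, and put $T_a=C_a\cup\bigcup_{l\in I}p_l(C_a)$. To choose $C_b$, let $T=T_1\cup\cdots\cup T_{b-1}$, and delete from $U_b$ all vertices with a neighbor in $T$. Classify the remaining vertices $v$ by the sets $N(p_l(v))\cap T$, $l\in I$. The number of classes is bounded, so one of them has chromatic number greater than $\tau$. Take $C_b$ in this class.

By Lemma \ref{exit}, each $C_a$ has a square edge with respect to each $A_l$. So we can keep $N$ indices in $I$, and choose an edge $u_av_a$ in each $C_a$ that is square for all of them. Put
$$y_{al}=p_l(u_a)\qquad\text{and}\qquad y'_{al}=p_l(v_a).$$
By the product Ramsey theorem, we can keep more than $\kappa+|V(F)|+|E(F)|$ values of $a$, and as many of $l$, so that the adjacency of $y_{al}$ and $y_{bj}$ depends only on how $a$ compares with $b$ and how $l$ compares with $j$. We can require the same for $y'_{al}$ and $y'_{bj}$.

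If two of the vertices $y_{al}$ were adjacent, then $\kappa+1$ of them along a row, a column, or a diagonal would form a clique. So these vertices form a stable set, and so do the vertices $y'_{al}$. For $a<b$, the vertices $y_{bj}$ and $y'_{bj}$ have the same neighbors in $T_a$. It follows that the sets
$$S_a=\{u_a,v_a\}\cup\{y_{al},y'_{al}:l\in I\}$$
are pairwise anticomplete.

For $i\neq j$, the path $z_i\,y_{ai}\,u_a\,y_{aj}\,z_j$ is induced and has length 4. The path $z_i\,y_{ai}\,u_a\,v_a\,y'_{aj}\,z_j$ has $y_{ai}y'_{aj}$ as its only possible chord, so it yields an induced path of length 5 or 3. Thus $S_a$ contains the interior of a switch between $z_i$ and $z_j$, and this interior is anticomplete to the other vertices $z_l$. Using a different $a$ for each edge of $F$ gives a frame.
\end{proof}

\section{Proofs of Theorems \ref{local} and \ref{main}}

\begin{proof}[Proof of Theorem \ref{local}]
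Suppose that the graphs with $\chi^2\leq\tau$ and no good subdivision have unbounded chromatic number. They form a hereditary class with $\omega\leq\tau$. Take the least $\kappa$ for which the subclass $\mathcal{G}$ with $\omega\leq\kappa$ has unbounded chromatic number. By the minimality of $\kappa$, the graphs in $\mathcal{G}$ are $(\kappa,\tau')$-tame for all sufficiently large $\tau'$.

Take the largest $\rho$ such that, for some $\tau'$, the class
$$\mathcal{G}'=\{G\in\mathcal{G}:\chi^{\rho-1}(G)\leq\tau'\}$$
has unbounded chromatic number. The value $\rho=3$ qualifies, and no value greater than $\rho_0$ does, by Lemma \ref{far}. The class $\mathcal{G}'$ is hereditary, and it is $\rho$-controlled by the maximality of $\rho$. By Lemma \ref{middle}, some graph in $\mathcal{G}'$ contains a frame, and hence a good subdivision. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
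Let $\mathcal{G}_\kappa$ be the hereditary class of graphs with $\omega\leq\kappa$ that have no induced $B_k$ and no good subdivision. We show by induction on $\kappa$ that $\chi$ is bounded on $\mathcal{G}_\kappa$. This is clear for $\kappa\leq1$.

Let $\tau$ bound $\chi$ on $\mathcal{G}_{\kappa-1}$. Then every graph in $\mathcal{G}_\kappa$ is $(\kappa,\tau)$-tame, and its neighborhoods have chromatic number at most $\tau$. By Theorem \ref{local}, the class $\mathcal{G}_\kappa$ is 2-controlled. By Lemma \ref{near}, there are $m$ and $s$ such that, in every graph of $\mathcal{G}_\kappa$, each set with an independent multicover of length $m$ has chromatic number at most $s$. Lemma \ref{quoted} now bounds $\chi$ on $\mathcal{G}_\kappa$. Taking $\kappa=k-1$ proves the theorem.
\end{proof}

\end{document}
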